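\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm,algorithm,geometry}
\newtheorem{Def}{Definition}[section]
\newtheorem{lemma}[Def]{Lemma}
\newtheorem{hypothesis}[Def]{Hypothesis}
\newtheorem{theorem}[Def]{Theorem}
\newtheorem{proposition}[Def]{Proposition}
\newtheorem{example}[Def]{Example}
\newtheorem{remark}[Def]{Remark}
\numberwithin{equation}{section}
\newcommand{\ud}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathscr D}
\newcommand{\T}{\mathcal T}
\newcommand{\ff}{\mathfrak f}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}

\title[H\"older continuity with measurable transport noise]{A dynamic domain method for the H\"older continuity of parabolic and kinetic equations with measurable transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
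\subjclass[2020]{60H15, 35B65, 35K10, 35Q84}
\keywords{De Giorgi--Nash--Moser estimate, transport noise, measurable coefficients, dynamic domain, stochastic Vlasov--Fokker--Planck equation}

\begin{abstract}
We prove that weak solutions of stochastic parabolic equations in divergence form are almost surely locally H\"older continuous when the diffusion and the transport noise have only bounded measurable coefficients. The exponent depends only on the dimension and the structure constants, and the H\"older norm satisfies moment bounds. This settles the interior De Giorgi--Nash--Moser problem for transport noise, where H\"older continuity was previously known for spatially smooth noise. The proof also covers kinetic Fokker--Planck equations and noise that is nonlinear in the gradient. It replaces nested cylinders by weighted domains that are refitted to the solution at the start of each time step.
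\end{abstract}

\maketitle

\section{Introduction}
In turbulent mixing and in plasma physics, unresolved fluctuations are often modelled by a vector field that is white in time and transports the unknown (see, e.g., \cite{BP22,DFV14}). Combined with diffusion in a heterogeneous medium, this leads to
\begin{equation}\label{eq:model}
\ud u+\T u\,\ud t=\dv_v(a\nabla_vu)\,\ud t+\sum_{k\ge1}b_k\cdot\nabla_vu\,\ud\beta_k(t),
\end{equation}
where the $\beta_k$ are independent Brownian motions and the integral is It\^o's. In the \emph{kinetic case}, $u$ depends on a position $x\in\R^d$ and a velocity $v\in\R^d$, and $\T=v\cdot\nabla_x$. In the \emph{parabolic case}, there is no $x$, $\T=0$, and $v$ is the space variable. The natural assumption is that $a$ and $b$ are adapted, bounded and measurable, with
\begin{equation}\label{eq:parab}
a\xi\cdot\xi-\frac12\sum_{k\ge1}(b_k\cdot\xi)^2\ge2\nu|\xi|^2,\qquad\xi\in\R^d,
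\end{equation}
for some $\nu>0$. We ask whether weak solutions are H\"older continuous under this assumption alone.

Without noise, the answer is the theorem of De Giorgi, Nash and Moser \cite{DeG57,Nash58,Mos64}. Its kinetic counterpart was developed in \cite{PP04,WZ09,GIMV19,GI23}. For parabolic equations whose noise does not act on the gradient, H\"older estimates were proved in \cite{DMH15,HWW17}. Transport noise is harder because it scales exactly like the diffusion. Dareiotis and Gerencs\'er \cite{DG15,DG17} obtained boundedness, a weak Harnack inequality, and almost sure continuity at each fixed point. The exceptional null set depends on the point, so this does not give continuous sample paths. Agresti, Sauerbrey and Veraar \cite{ASV25} describe H\"older continuity as a key open problem. They prove it when the $b_k$ are sufficiently smooth in space, by removing the noise with a stochastic flow. To our knowledge, the case of measurable $b_k$ has remained open, in both the parabolic and the kinetic setting.

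There are three obstacles. First, measurable $b_k$ need not generate a flow. Second, the decay of the oscillation at a given scale can fail with positive probability. To treat all points at once, one has to multiply these probabilities over many scales. But cylinders shrinking to a point all contain the same final piece of the Brownian path. Third, the oscillation over a cylinder is not known at the time when the cylinder begins, so dividing by it destroys adaptedness.

We overcome these obstacles by refitting a domain at each time step, an idea loosely inspired by the dynamic domain semi-Lagrangian method of Cui, Sheng, Zhang and Zhou \cite{CSZZ25} for stochastic Vlasov equations. That method does not fix in advance a domain that is large enough for the worst noise. It refits the domain at each step from the current solution, traces characteristics backwards, and pays an additive error for what is cut off. Its error recursion keeps the supremum over points outside the expectation, so that each step meets fresh noise. Our iteration has a similar shape, but concerns the oscillation of the exact solution. The time steps are disjoint and shrink geometrically. The domain consists of a weight in phase space together with a centre and an amplitude for the values of $u$, and all of these are known at the start of the step. We measure the oscillation in $L^q$ with $q$ large. A shift of the centre of relative size $1/q$ then gains a large factor (Proposition \ref{prop:step}).

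Theorem \ref{thm:moment} shows that, for all $q\ge q_0$, the $q$th moment of the interior $C^{1/q}$ norm is controlled by that of the $L^q$ norm. Theorem \ref{thm:as} shows that every weak solution of \eqref{eq:model}--\eqref{eq:parab} is almost surely locally H\"older continuous, with the deterministic exponent $1/q_0$. Both results allow lower order terms and nonlinear coefficients. They are interior results, and we do not optimize the integrability required of the forcing.

Several other ingredients have known origins. The logarithmic transform goes back to Nash and Moser, and comparison with the Kolmogorov semigroup is used in \cite{PP04,GI23}. Carrying a tail through the iteration is familiar from nonlocal equations \cite{Sil06,CCV11}. The observation that a positive proportion of good scales suffices appears in the work of Gerencs\'er on boundary regularity \cite{Ger19}.

Section \ref{S2} fixes the class of equations and collects two tools. Section \ref{S3} constructs the dynamic domains and proves the one-step estimate. The main theorems are stated and proved in section \ref{S4}, and section \ref{S5} applies them to three equations.

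\section{Preliminaries}\label{S2}
Let $n\in\{0,d\}$ and $z=(x,v)\in\R^n\times\R^d$. The operators $\nabla$, $\dv$ and $\Delta$ act on $v$ only. We set
\begin{gather*}
\T=v\cdot\nabla_x,\qquad S_tz=(x+tv,v),\qquad\delta_rz=(r^3x,rv),\qquad Q=3n+d,\\
|z|_*=(|x|^2+|v|^6)^{1/6},\qquad\D_R=\{z:|z|_*<R\}.
\end{gather*}
If $n=0$, the variable $x$ is deleted, so that $\T=0$ and $S_t$ is the identity. The map $S_t$ preserves volume, and $\delta_r$ has determinant $r^Q$. Integrals without a differential are taken in $z$, and $\|\cdot\|_p$ is the norm of $L^p(\R^{n+d})$. We write $u_t=u(t,\cdot)$. The $\beta_k$ are independent $(\mathscr F_t)$-Brownian motions on a filtered probability space that satisfies the usual conditions.

\begin{hypothesis}\label{hyp}
Let $0<\nu\le1\le\Lambda$, and let $\mathcal O\subset\R^{n+d}$ be open. The progressively measurable random fields $u,A,h,B=(B_k),\ff$ on $[0,T]\times\mathcal O$ take values in $\R,\R^d,\R,\ell^2,[0,\infty)$, respectively, and satisfy the following conditions almost surely.
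\begin{enumerate}
\item[(A1)] $u\in C([0,T];L^2_{\rm loc}(\mathcal O))$ and $\nabla u,\ff\in L^2(0,T;L^2_{\rm loc}(\mathcal O))$.
\item[(A2)] When tested against functions in $C_c^\infty(\mathcal O)$,
\[
\ud u+\T u\,\ud t=(\dv A+h)\,\ud t+\sum_kB_k\,\ud\beta_k.
\]
\item[(A3)] Almost everywhere,
\[
|A|+|h|+|B|\le\Lambda|\nabla u|+\ff,\qquad
\mathcal Q:=A\cdot\nabla u-\tfrac12|B|^2\ge\nu|\nabla u|^2-\ff^2.
\]
\end{enumerate}
\end{hypothesis}

We then call $u$ a \emph{solution with forcing $\ff$}. Equation \eqref{eq:model} corresponds to $A=a\nabla u$, $B_k=b_k\cdot\nabla u$ and $h=\ff=0$.

\begin{lemma}\label{lem:ito}
Let $u$ be a solution, let $\varphi\in C^2(\R)$ have bounded second derivative, and let $\chi\in C_c^\infty([0,T]\times\mathcal O)$. With $\varphi,\varphi',\varphi''$ evaluated at $u$,
\[
\ud\int\varphi\chi=\int\big[\varphi(\partial_t+\T)\chi-\varphi'A\cdot\nabla\chi-\varphi''\mathcal Q\chi+\varphi'h\chi\big]\ud t+\sum_k\int\varphi'B_k\chi\;\ud\beta_k.
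\]
\end{lemma}
\begin{proof}
Let $\theta$ be a standard mollifier on $\R^{n+d}$, and denote by a superscript $\epsilon$ the convolution with $\epsilon^{-n-d}\theta(\cdot/\epsilon)$. On the support of $\chi$, for small $\epsilon$,
\[
\ud u^\epsilon=(-\T u^\epsilon+e_\epsilon+\dv A^\epsilon+h^\epsilon)\,\ud t+\sum_kB_k^\epsilon\,\ud\beta_k.
\]
The commutator $e_\epsilon=\T u^\epsilon-(\T u)^\epsilon$ is the convolution of $u$ with $\epsilon^{-n-d}(\T\theta)(\cdot/\epsilon)$. Since $\T\theta$ has mean zero, $e_\epsilon\to0$ in $L^2_{\rm loc}$ (cf.\ \cite{DL89}). Apply It\^o's formula to $\varphi(u^\epsilon)\chi$ at each point, integrate in $z$, and integrate by parts in the terms containing $\T$ and $\dv$.

Almost surely, $u^\epsilon\to u$ in $C([0,T];L^2_{\rm loc})$, and $\nabla u^\epsilon,A^\epsilon,h^\epsilon,B^\epsilon$ converge in $L^2(0,T;L^2_{\rm loc})$. Moreover, $\varphi'$ is Lipschitz and $\varphi''(u^\epsilon)\to\varphi''(u)$ boundedly in measure. Hence the drift terms converge, and the stochastic integrands converge in $L^2(0,T;\ell^2)$. This proves the formula.
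\end{proof}

\begin{remark}\label{rem:inv}
The class of solutions with given $\nu$ and $\Lambda$ is preserved by three operations.

(1) If $\gamma$ and $c$ are $\mathscr F_0$-measurable, then $\gamma(u-c)$ is a solution with forcing $|\gamma|\ff$.

(2) For $0<r\le1$, the function
\begin{equation}\label{eq:rescale}
U(s,y)=u(t+r^2s,\,S_{r^2s}z+\delta_ry)
\end{equation}
is a solution for the Brownian motions $r^{-1}(\beta_k(t+r^2s)-\beta_k(t))$. The fields $A,h,B,\ff$ are replaced by $rA,r^2h,rB,r\ff$, evaluated at the same point as $u$. This follows from Lemma \ref{lem:ito} with $\varphi(u)=u$.

(3) The measure $\PP$ may be replaced by a probability measure with a positive $\mathscr F_0$-measurable density, since the $\beta_k$ remain Brownian motions.
\end{remark}

Let $P_t$ be the semigroup generated by $\Delta-\T$. It is given by
\[
P_tZ(z)=\int\Gamma_t(z-S_tz')Z(z')\,\ud z',\qquad\Gamma_t(z)=t^{-Q/2}\Gamma_1(\delta_{t^{-1/2}}z),
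\]
where $\Gamma_1$ is a nondegenerate Gaussian density. It is positivity preserving, contractive on every $L^p$, and strongly continuous on $L^2$. It also satisfies $\int_0^\infty\|\nabla P_tZ\|_2^2\,\ud t\le\|Z\|_2^2$.

\begin{lemma}\label{lem:semi}
Let $2\le p<2+4/Q$. Then $\int_0^1\|P_tZ\|_p^p\,\ud t\le C_p\|Z\|_2^p$. For progressively measurable $\tilde A,\tilde h,\tilde B$, the process
\[
\mathcal R_t=\int_0^tP_{t-s}(\dv\tilde A_s+\tilde h_s)\,\ud s+\sum_k\int_0^tP_{t-s}\tilde B_{k,s}\,\ud\beta_k(s)
\]
satisfies
\[
\E\int_0^1\|\mathcal R_t\|_p^p\,\ud t\le C_p\E\Big(\int_0^1\big(\|\tilde A_s\|_2^2+\|\tilde h_s\|_2^2+\|\tilde B_s\|_2^2\big)\ud s\Big)^{p/2}.
\]
\end{lemma}
\begin{proof}
Put $\vartheta=\frac Q2(\frac12-\frac1p)$, so that $\vartheta p<1$. The kernel of $P_t\dv$ is $((t\nabla_x+\nabla)\Gamma_t)(z-S_tz')$. Volume preservation, scaling and Young's inequality give
\[
\|P_tZ\|_p\le Ct^{-\vartheta}\|Z\|_2,\qquad\|P_t\dv Z\|_p\le Ct^{-1/2-\vartheta}\|Z\|_2.
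\]
This proves the first claim. The function $t^{-1/2-\vartheta}$ belongs to $L^\iota(0,1)$ for $1/\iota=1/2+1/p$. Young's inequality in time therefore bounds the first term of $\mathcal R$.

By the Burkholder--Davis--Gundy (BDG) and Minkowski inequalities, the $p$th moment of the $L^p$ norm of the second term is at most
\[
C\E\Big(\int_0^t(t-s)^{-2\vartheta}\|\tilde B_s\|_2^2\,\ud s\Big)^{p/2}.
\]
Integrate in $t$ and use $t^{-2\vartheta}\in L^{p/2}(0,1)$.
\end{proof}

\section{Dynamic domain method}\label{S3}
We prove weighted energy estimates in subsection \ref{S3.1} and a logarithmic estimate in subsection \ref{S3.2}. Subsection \ref{S3.3} combines them into one update of the domain. Fix the integers
\[
\bar d=1+n+d,\qquad N=6\bar d+6,\qquad m=N+Q+2.
\]
Unless stated otherwise, the constants in this section depend only on $d,\nu,\Lambda$. In particular, \emph{they do not depend on the exponent $q$ or on the radius $R$}.

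\subsection{Weighted energy estimates}\label{S3.1}
Choose $\zeta\in C_c^\infty(\D_1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $\D_{1/2}$. For $R\ge2$, define
\[
\rho(z)=(1+|z|_*^6)^{-m},\qquad\eta=\eta_R=\rho\,\zeta(\delta_{1/R}\,\cdot)^2,\qquad\ell=\ell_R=R^{-6m}\one_{\D_R}.
\]
The weight $\ell$ will measure the truncation error. We have $|\nabla\rho|+|\Delta\rho|+|\T\rho|\le C\rho$. The corresponding derivatives of $\zeta(\delta_{1/R}\,\cdot)$ are bounded, and they are supported where $\rho\le C\ell$. Hence
\begin{equation}\label{eq:weight}
|\nabla\eta|^2\le C\eta(\eta+\ell),\qquad|\Delta\eta|+|\T\eta|\le C_0(\eta+\ell),\qquad\int\eta\le C,\qquad\int\ell\le\frac CR.
\end{equation}
Also, $\eta\ge1/C$ on $\D_1$, and on $\D_2$ if $R\ge4$. For the rest of this section, solutions are defined for $t\in[0,1]$ on a neighbourhood of $\overline{\D_R}$, and stopping times take values in $[0,1]$.

\begin{lemma}\label{lem:convex}
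Let $u$ be a solution, and let $\varphi\in C^2(\R)$ be convex with bounded second derivative.
\begin{enumerate}
\item[(1)] If $(\varphi')^2\le\Psi\varphi''$ for a function $\Psi\ge0$, then
\begin{equation}\label{eq:energy}
\ud\int\varphi\eta+\frac\nu2\int\varphi''|\nabla u|^2\eta\;\ud t\le C\int\big[(|\varphi|+\Psi)(\eta+\ell)+\varphi''\ff^2\eta\big]\ud t+\ud M,
\end{equation}
where $M$ is a continuous local martingale with $M_0=0$ and
\[
\ud\langle M\rangle\le C\Big(\int\Psi\eta\Big)\Big(\int\varphi''(|\nabla u|^2+\ff^2)\eta\Big)\ud t.
\]
\item[(2)] Let $\tau$ be a stopping time such that
\[
\mathcal I:=\int_0^\tau\!\!\int\Big[\big((\varphi')^2(|\nabla u|^2+\ff^2)+(\varphi'')^2\ff^4+\varphi_+^2\big)\eta+\varphi^2\ell\Big]\ud t<\infty\quad\text{a.s.}
\]
Then there is a random field $\mathcal R$ such that, almost everywhere on $\{t\le\tau\}$,
\begin{equation}\label{eq:duhamel}
e^{C_0t}\eta\,\varphi(u_t)\le P_t\big(\eta\,\varphi(u_0)\big)+\mathcal R_t,
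\end{equation}
and $\E\int_0^1\|\mathcal R_t\|_p^p\,\ud t\le C_p\E[\mathcal I^{p/2}]$ for $2\le p<2+4/Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take $\chi=\eta$ in Lemma \ref{lem:ito}. By (A3) and \eqref{eq:weight}, the two drift terms containing $\varphi'$ are bounded by
\[
C(\varphi''\eta)^{1/2}(|\nabla u|+\ff)\big(\Psi(\eta+\ell)\big)^{1/2}.
\]
Young's inequality and the lower bound on $\mathcal Q$ give \eqref{eq:energy}. The bound on $\langle M\rangle$ follows from the Cauchy--Schwarz inequality.

(2) Fix $t$ and a nonnegative $\chi_0\in C_c^\infty(\R^{n+d})$. The function $g_s=P_{t-s}^*\chi_0$ is smooth and nonnegative, and $(\partial_s+\T+\Delta)g=0$. Put $\eta^s=e^{C_0s}\eta$ and apply Lemma \ref{lem:ito} with $\chi=\eta^sg_s$. We use the identity
\[
-\int\varphi\eta^s\Delta g=\int\eta^s\varphi'\nabla u\cdot\nabla g-\int g\,(\varphi'\nabla u\cdot\nabla\eta^s+\varphi\Delta\eta^s).
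\]
It gives
\[
\ud\int\varphi\eta^sg=\int(-\tilde A\cdot\nabla g+Hg)\,\ud s+\sum_k\int\tilde B_kg\;\ud\beta_k,
\]
where $\tilde A=\eta^s\varphi'(A-\nabla u)$, $\tilde B=\eta^s\varphi'B$, and
\[
H=\varphi(\partial_s+\T-\Delta)\eta^s-\varphi'(A+\nabla u)\cdot\nabla\eta^s-\varphi''\mathcal Q\eta^s+\varphi'h\eta^s.
\]
By \eqref{eq:weight}, $-C\ell\le(\partial_s+\T-\Delta)\eta^s\le C(\eta+\ell)$. Therefore
\[
H\le\tilde h:=C\big[\varphi_+\eta+|\varphi|\ell+|\varphi'|(|\nabla u|+\ff)\eta^{1/2}+\varphi''\ff^2\eta\big].
\]
Define $\mathcal R$ as in Lemma \ref{lem:semi}, with $\tilde A,\tilde h,\tilde B$ multiplied by $\one_{\{s\le\tau\}}$. On $\{t\le\tau\}$, we have obtained \eqref{eq:duhamel} tested against $\chi_0$. A countable dense family of such $\chi_0$ gives \eqref{eq:duhamel} itself. Finally, $\int_0^\tau(\|\tilde A\|_2^2+\|\tilde h\|_2^2+\|\tilde B\|_2^2)\,\ud s\le C\mathcal I$, so Lemma \ref{lem:semi} gives the bound on $\mathcal R$.
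\end{proof}

For $q\ge2$, we associate with a solution $u$ the processes
\begin{gather*}
Y_t=\int|u_t|^q\eta,\qquad D_t=q^2\int|u_t|^{q-2}|\nabla u_t|^2\eta,\\
G_t=\int_0^t\!\!\int\Big[\big((q\ff)^q+(q\ff)^{q\vee4}\big)\eta+|u|^q\ell\Big]\ud s.
\end{gather*}
We write $Y[u]$ and $G[u]$ when the solution has to be specified. The process $G$ collects the forcing and the truncation error.

\begin{lemma}\label{lem:moment}
There is $\kappa\in(0,1/Q]$ such that the following statements hold whenever $q\ge2$, $R\ge2$ and $G_1<\infty$ almost surely.
\begin{enumerate}
\item[(1)] For every stopping time $\tau$ and every $t\in[0,1]$,
\begin{equation}\label{eq:first}
\E[\one_{\{\tau\le t\}}Y_t]\le C\E[\one_{\{\tau\le t\}}(Y_\tau+G_t-G_\tau)].
\end{equation}
If $q\ge4$, then also
\begin{equation}\label{eq:cacc}
\E\int_{\D_1}|u_1|^q\le C\E\int_{1/2}^1\int_{\D_2}\big(|u|^q+(q\ff)^q\big)\ud t.
\end{equation}
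\item[(2)] If $Y_0\le1$ and $G_\tau\le1$ almost surely, then
\begin{equation}\label{eq:higher}
\E\Big(\sup_{t\le\tau}Y_t+\int_0^\tau D_t\,\ud t\Big)^{1+\kappa}+\E\int_0^\tau\!\!\int(\eta^2|u|^q)^{1+\kappa}\,\ud t\le C.
\end{equation}
\item[(3)] Suppose that $\ff\le\ff_0+\Lambda_0|u|$, and that $G$ is defined with $\ff_0$ in place of $\ff$. Then (2) holds with the same $\kappa$ and with $C$ depending also on $q$ and $\Lambda_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $L\ge1$, define $\varphi$ by $\varphi(0)=\varphi'(0)=0$ and $\varphi''(s)=q(q-1)(|s|\wedge L)^{q-2}$. Since $\varphi''$ is nondecreasing in $|s|$, we have $(\varphi')^2\le2\varphi\varphi''$. Since $\varphi\ge(|s|\wedge L)^{q-2}s^2$, we also have
\begin{equation}\label{eq:power}
s^2\varphi''\le q^2\varphi,\qquad\varphi''\le q^2\varphi^{1-2/q},\qquad\varphi''\ff^2\le\varphi+(q\ff)^q.
\end{equation}
As $L\to\infty$, the functions $\varphi$ and $\varphi''$ increase to $|s|^q$ and $q(q-1)|s|^{q-2}$. By monotone convergence, it suffices to prove the estimates uniformly in $L$, with $Y=\int\varphi\eta$ and $D=\int\varphi''|\nabla u|^2\eta$. Lemma \ref{lem:convex}(1) with $\Psi=2\varphi$ gives
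\begin{equation}\label{eq:Y}
\ud Y+\tfrac\nu2D\,\ud t\le C(Y\ud t+\ud G)+\ud M,\qquad
\ud\langle M\rangle\le C_1YD\,\ud t+CY(Y\ud t+\ud G).
\end{equation}

(1) By \eqref{eq:Y}, the process $e^{-Ct}Y_t-CG_t$ is a local supermartingale. Localization after $\tau$ and Fatou's lemma give \eqref{eq:first}. To obtain \eqref{eq:cacc}, take $R=2$, $t=1$ and a deterministic $\tau$, and average over $\tau\in[1/2,1]$.

(2) Let $X=1+Y$ and $\kappa=\min\{1/Q,\nu/(2C_1)\}$. By It\^o's formula and \eqref{eq:Y}, the drift of $X^{1+2\kappa}$ is at most
\[
(1+2\kappa)X^{2\kappa}(\kappa C_1-\tfrac\nu2)D\,\ud t+CX^{1+2\kappa}(\ud t+\ud G).
\]
The first term is nonpositive, so $X^{1+2\kappa}e^{-C(t+G)}$ is a nonnegative supermartingale. Put $X^*=\sup_{t\le\tau}X_t$. The maximal inequality gives $\PP(X^*>s)\le Cs^{-1-2\kappa}$, and hence $\E(X^*)^{1+\kappa}\le C$.

Next, put $\bar D=\int_0^\tau D\,\ud t$. By \eqref{eq:Y},
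\[
\bar D\le CX^*+C|M_\tau|,\qquad\langle M\rangle_\tau\le CX^*(\bar D+X^*).
\]
The BDG and Young inequalities give $\E\bar D^{1+\kappa}\le C+\frac12\E\bar D^{1+\kappa}$. We may absorb the last term after stopping when $\int_0^tD\,\ud s$ reaches a large level. This bounds the first term in \eqref{eq:higher}.

For the second term, let $\psi=(1+\varphi)^{1/2}$. The inequality $(\varphi')^2\le2\varphi\varphi''$ and \eqref{eq:power} show that
\[
(\psi')^2\le\varphi'',\qquad0\le\psi''\le\frac{\varphi''}{2\psi}\le q^2\psi^{1-4/q},\qquad(\psi'')^2\ff^4\le\psi^2+(q\ff)^{q\vee4}.
\]
Thus Lemma \ref{lem:convex}(2) applies to $\psi$, with $\mathcal I\le C(X^*+\bar D)$. On $\{t\le\tau\}$, we have $0\le\eta\psi(u_t)\le P_t(\eta\psi(u_0))+\mathcal R_t$, and $\|\eta\psi(u_0)\|_2\le C$. Taking $p=2+2\kappa$ and using Lemma \ref{lem:semi} proves \eqref{eq:higher}.

(3) The forcing entered only through $\varphi''\ff^2$ and $\psi''\ff^2$. By \eqref{eq:power}, the part $\Lambda_0|u|$ adds at most $2\Lambda_0^2q^2\varphi$ and $\Lambda_0^2q^2\psi$ to these terms, respectively. The constant $C_1$, and hence $\kappa$, is unchanged.
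\end{proof}

\subsection{Logarithmic estimate}\label{S3.2}
Let $\mathfrak m$ be the product of $\PP$ with the Lebesgue measure in $(t,z)$. The next lemma shows that, outside a set of small measure, a normalized solution stays below $1$ by much more than $1/q$.

\begin{lemma}\label{lem:log}
There is $\mu>0$ with the following property. Let $R\ge q\ge4$. Let $w$ be a solution and $\tau$ a stopping time such that, almost surely,
\[
Y_0\le1,\qquad G_\tau\le1,\qquad G_1<\infty,\qquad|\{w_0\le0\}\cap\D_1|\ge\tfrac12|\D_1|.
\]
Then
\[
\mathfrak m\Big(\tfrac12\le t\le\tau,\ z\in\D_2,\ w>1-\frac{q^\mu-1}q\Big)\le\frac C{\log q}.
\]
\end{lemma}
\begin{proof}
With $y=q(s-1)$, define
\[
\Phi(s)=\begin{cases}-\log(1-y),&s\le1,\\ y+y^2/2,&s\ge1.\end{cases}
\]
Then $\Phi\in C^2(\R)$ is increasing, $0<\Phi''\le q^2$, and $(\Phi')^2=\Phi''$ on $(-\infty,1]$. For $s\ge1$, Bernoulli's inequality gives $s^{q/2}\ge1+y/2$ and $s^{(q-2)/2}\ge s^{q/4}\ge1+y/4$. Consequently, for all $s\in\R$,
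\begin{equation}\label{eq:Phi}
\begin{gathered}
(\Phi')^2\le4(1+|s|^q)\Phi'',\qquad(\Phi')^2\le\Phi''+16q^2|s|^{q-2},\\
\Phi_+\le8|s|^{q/2},\qquad|\Phi|\le C(\log q+|s|^{q/2}).
\end{gathered}
\end{equation}

Apply \eqref{eq:energy} to $\Phi$ with $\Psi=4(1+|s|^q)$, and note that $\Phi''\ff^2\le1+(q\ff)^q$. Up to time $\tau$, the quantity $|\int\Phi(w_t)\eta|$ and the time integral of the drift on the right of \eqref{eq:energy} are at most $C(\log q+\sup_{t\le\tau}Y_t)$. After localizing the martingale, \eqref{eq:higher} gives
\begin{equation}\label{eq:loggrad}
\E\int_0^\tau\!\!\int\Phi''(w)|\nabla w|^2\eta\;\ud t\le C\log q.
\end{equation}

We now apply Lemma \ref{lem:convex}(2) to $\Phi$. By \eqref{eq:Phi},
\[
(\Phi')^2\ff^2+(\Phi'')^2\ff^4+\Phi_+^2\le C\big(1+|w|^q+(q\ff)^q\big),\qquad\Phi^2\le C(\log^2q+|w|^q).
\]
The term $(\Phi')^2|\nabla w|^2$ is controlled by \eqref{eq:Phi}, \eqref{eq:loggrad} and \eqref{eq:higher}. Since $\int\ell\le C/q$, we obtain $\E\,\mathcal I\le C\log q$.

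Let $\Sigma=\{w_0\le0\}\cap\D_1$. On $\Sigma$, we have $\Phi(w_0)\le-\log q$. Hence
\[
\eta\Phi(w_0)\le8\eta|w_0|^{q/2}-(\log q)\,\eta\one_\Sigma.
\]
The kernel of $P_t$ is bounded below on compact sets for $t\in[1/2,1]$. Thus $P_t(\eta\one_\Sigma)\ge2\mu_1$ on $[1/2,1]\times\D_2$ for a constant $\mu_1>0$. Put $\mathcal R'_t=\mathcal R_t+8P_t(\eta|w_0|^{q/2})$. For $1/2\le t\le\tau$ and $z\in\D_2$, \eqref{eq:duhamel} gives
\[
e^{C_0t}\eta\Phi(w_t)\le-2\mu_1\log q+\mathcal R_t',\qquad\E\int_0^1\|\mathcal R_t'\|_2^2\,\ud t\le C\log q.
\]
By Chebyshev's inequality, $\mathcal R'\le\mu_1\log q$ outside a set of $\mathfrak m$-measure at most $C/\log q$. Outside that set, $\Phi(w)\le-\mu\log q$ with $\mu=e^{-C_0}\mu_1$. This says that $1+q(1-w)\ge q^\mu$.
\end{proof}

\subsection{Dynamic domain update}\label{S3.3}
The following proposition is the central estimate. In one time step, the domain shrinks by a factor $\lambda$ and the $q$th moment of the oscillation gains a large power of $\lambda$.

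\begin{proposition}\label{prop:step}
There are $\lambda\in(0,1/2)$ and $q_0\ge N+Q+3$, depending only on $d,\nu,\Lambda$, such that for $R\ge q\ge q_0$ every solution $u$ satisfies
\begin{equation}\label{eq:step}
\E\inf_{c\in\R}\int|u_1(\delta_\lambda y)-c|^q\eta_{R/\lambda}(y)\,\ud y\le\lambda^{N+1}\,\E[Y_0+qG_1].
\end{equation}
\end{proposition}
\begin{proof}
We may assume that the right side is finite. Let $\lambda\in(0,1/2)$, to be fixed below, and put $K=4m\log(1/\lambda)$. The constants $C$ do not depend on $\lambda$. We write $o(1)$ for a quantity that depends only on $d,\nu,\Lambda,\lambda,q$ and tends to zero as $q\to\infty$ with $\lambda$ fixed.

\textit{Choice of the domain.} For $\epsilon>0$, define the $\mathscr F_0$-measurable amplitude $\Xi>0$ by
\[
\Xi^q=Y_0[u]+q\,\E G_1[u]+\epsilon.
\]
Choose an $\mathscr F_0$-measurable sign $\varsigma$ such that $\varsigma u_0\le0$ on at least half of $\D_1$. Let $w=\varsigma u/\Xi$, and let $\PP'$ have density $\Xi^q/\E\Xi^q$ with respect to $\PP$. By Remark \ref{rem:inv}, $w$ is a solution under $\PP'$, and
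\[
Y_0[w]\le1,\qquad\E'G_1[w]=\frac{\E G_1[u]}{\E\Xi^q}\le\frac1q.
\]
We choose $c=-\varsigma\Xi K/q$ in \eqref{eq:step} and put $\tilde w=w+K/q$. After the substitution $z=\delta_\lambda y$, it suffices to prove
\begin{equation}\label{eq:goal}
\lambda^{-Q}\,\E'\int|\tilde w_1(z)|^q\rho(\delta_{1/\lambda}z)\,\zeta(\delta_{1/R}z)^2\,\ud z\le\lambda^{N+1}.
\end{equation}
Indeed, multiplying \eqref{eq:goal} by $\E\Xi^q$ and letting $\epsilon\to0$ gives \eqref{eq:step}. From now on we drop the primes, and $Y,G,\ff$ refer to $w$. We shall use repeatedly that
\begin{equation}\label{eq:shift}
|\tilde w|^q\le\max\{1,|w|\}^q(1+K/q)^q\le e^K(1+|w|^q).
\end{equation}
Moreover, $\E Y_t\le C$ for all $t\in[0,1]$, by \eqref{eq:first}.

\textit{Exterior part.} If $|z|_*\ge1$, then $\rho(\delta_{1/\lambda}z)\le2^m\lambda^{6m}\rho(z)$. By \eqref{eq:shift}, this region contributes at most
\begin{equation}\label{eq:far}
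C\lambda^{6m-Q}e^K(1+\E Y_1)\le C\lambda^{2m-Q}
\end{equation}
to the left side of \eqref{eq:goal}.

\textit{Interior part.} The function $\tilde w$ is a solution with the same forcing as $w$. By \eqref{eq:cacc}, the region $\D_1$ contributes at most
\begin{equation}\label{eq:near}
C\lambda^{-Q}\Big(\E\int_{1/2}^1\int_{\D_2}|\tilde w|^q\,\ud t+\frac1q\Big).
\end{equation}
Let $\tau=1\wedge\inf\{t:G_t\ge1\}$. Then $G_\tau\le1$ and $\PP(\tau<1)\le1/q$. We split $\Omega\times[1/2,1]\times\D_2$ into three sets.

(a) On $\{t>\tau\}$, we use \eqref{eq:shift}, \eqref{eq:first}, H\"older's inequality and \eqref{eq:higher}. The integral of $|\tilde w|^q$ over this set is at most
\[
Ce^K\big(\PP(\tau<1)+\E[\one_{\{\tau<1\}}Y_\tau]+\E G_1\big)\le Ce^Kq^{-\kappa/(1+\kappa)}=o(1).
\]

(b) Consider the part of $\{t\le\tau\}$ where $w<-2$ or $w>1-(q^\mu-1)/q$. By Markov's inequality and Lemma \ref{lem:log}, its measure is at most $C2^{-q}+C/\log q$. By \eqref{eq:shift}, H\"older's inequality and the second term of \eqref{eq:higher}, the integral over it is at most
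\[
Ce^K(\log q)^{-\kappa/(1+\kappa)}=o(1).
\]

(c) On the remaining set, $-2\le w\le1-(q^\mu-1)/q$. Where $\tilde w\ge0$, we have $|\tilde w|^q\le\exp(K+1-q^\mu)=o(1)$. Where $\tilde w<0$,
\[
|\tilde w|^q=|w|^q\Big(1-\frac K{q|w|}\Big)^q\le e^{-K/2}|w|^q=\lambda^{2m}|w|^q.
\]
The integral over this set is therefore at most $C\lambda^{2m}+o(1)$.

Combining (a)--(c) with \eqref{eq:far} and \eqref{eq:near}, we bound the left side of \eqref{eq:goal} by $C\lambda^{2m-Q}+o(1)$. Since $2m-Q\ge N+2$, we can fix $\lambda$ so that the first term is at most $\lambda^{N+1}/2$. We then choose $q_0$ so that the second term has the same bound for all $q\ge q_0$.
\end{proof}

Algorithm \ref{algo} lists the domains to which Proposition \ref{prop:step} will be applied. It is a construction used in the proof, and it involves the exact solution.

\begin{algorithm}[htb]
\caption{Dynamic domains ending at the point $(t,z)$ at level $k$.}\label{algo}
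Fix $q\ge q_0$ and $\varrho\in(0,1)$. Put $r_i=\lambda^i\varrho/q$ and $R_i=\varrho/r_i$.

Trace back the free characteristic: $t_k=t$, $t_i=t_{i+1}-r_i^2$, and $z_i=S_{t_i-t}z$.

\textbf{for} $i=0,\ldots,k$, \textbf{do}
\begin{enumerate}
\item[(1)] Let $U^i$ be the rescaled solution \eqref{eq:rescale} with base point $(t_i,z_i)$ and radius $r_i$.
\item[(2)] Let $c_i$ be the minimizer of $c\mapsto\int|U^i_0-c|^q\eta_{R_i}$, and let $J_i$ be the minimum.
\item[(3)] Let $G^i=G_1[U^i-c_i]$, computed with $R=R_i$.
\end{enumerate}
\textbf{end for}
\end{algorithm}

The minimizer $c_i$ is unique by strict convexity, and it is $\mathscr F_{t_i}$-measurable. We have $U^{i+1}_0(y)=U^i_1(\delta_\lambda y)$ and $R_{i+1}=R_i/\lambda$. Proposition \ref{prop:step}, applied to $U^i-c_i$, therefore gives
\begin{equation}\label{eq:recursion}
\E J_{i+1}\le\lambda^{N+1}\,\E J_i+q\,\E G^i,\qquad0\le i<k.
\end{equation}

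\section{Regularity analysis}\label{S4}
In this section, H\"older norms refer to the Euclidean distance in $(t,z)\in\R^{\bar d}$, and a solution is identified with its continuous representative. The exponent $q_0=q_0(d,\nu,\Lambda)$ is the one given by Proposition \ref{prop:step}.

\begin{theorem}\label{thm:moment}
Assume Hypothesis \ref{hyp}. Let $q\ge q_0$, and let $\mathcal K\subset(0,T)\times\mathcal O$ be compact. Then
\[
\E\|u\|_{C^{1/q}(\mathcal K)}^q\le C\,\E\int_0^T\!\!\int_{\mathcal O}(|u|^q+\ff^q)\,\ud z\,\ud t,
\]
where $C$ depends only on $d,\nu,\Lambda,q,\mathcal K,T$ and $\mathcal O$.
\end{theorem}
\begin{proof}
Denote the expectation on the right by $\mathcal N$, and assume that it is finite. In this proof, $C$ has the dependence stated in the theorem. By a covering argument, we may take $\mathcal K$ to be a closed Euclidean ball.

Choose a compact neighbourhood $\mathcal K_1$ of $\mathcal K$ and a compact neighbourhood $\mathcal K_2$ of $\mathcal K_1$, both inside $(0,T)\times\mathcal O$. Fix $\varrho\in(0,1)$ so small that the following holds for $|s|\le\varrho^2$ and $|y|_*\le\varrho$:
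\[
(t+s,S_sz)\in\mathcal K_1\ \text{ if }(t,z)\in\mathcal K,\qquad
(t+s,S_sz+y)\in\operatorname{int}\mathcal K_2\ \text{ if }(t,z)\in\mathcal K_1.
\]
Since $\sum_ir_i^2\le\varrho^2$, Algorithm \ref{algo} uses only values of $u$ in $\mathcal K_2$ when $(t,z)\in\mathcal K_1$. Applying \eqref{eq:cacc} on small rescaled cylinders gives
\begin{equation}\label{eq:slice}
\sup_t\E\int\one_{\mathcal K_2}(t,z)|u(t,z)|^q\,\ud z\le C\mathcal N.
\end{equation}

\textit{Truncation error.} Fix $(t,z)\in\mathcal K_1$ and $k\ge0$. By minimality, $J_i\le\int|U_0^i|^q\eta_{R_i}$, and hence $|c_i|^q\le C\int|U_0^i|^q\eta_{R_i}$. Together with \eqref{eq:slice}, this yields
\[
\E J_i+\E|c_i|^q\le Cr_i^{-Q}\mathcal N.
\]
The forcing of $U^i$ carries a factor $r_i$, and the change of variables in $(s,y)$ has Jacobian $r_i^{Q+2}$. Since $\ell_{R_i}=(r_i/\varrho)^{6m}\one_{\D_{R_i}}$, we obtain
\begin{equation}\label{eq:trunc}
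\E G^i\le C\big(r_i^{q-Q-2}+r_i^{6m-Q-2}+r_i^{6m-2Q}\big)\mathcal N\le Cr_i^{N+1}\mathcal N.
\end{equation}

\textit{Decay of the oscillation.} Iterating \eqref{eq:recursion} and using \eqref{eq:trunc}, we find
\[
\E J_k\le C(k+1)\lambda^{(N+1)k}\mathcal N\le Cr_k^N\mathcal N.
\]
Apply \eqref{eq:first} to $U^k-c_k$ with $\tau=0$, and use \eqref{eq:trunc} once more. This gives
\begin{equation}\label{eq:decay}
\E\int_0^1\!\!\int_{\D_1}|U^k-c_k|^q\,\ud y\,\ud s\le Cr_k^N\mathcal N,
\end{equation}
uniformly in $(t,z)\in\mathcal K_1$ and $k\ge0$.

\textit{Passage to the supremum.} Let $(t^*,z^*)\in\mathcal K$ and $r=r_k$. Use the base point $t=t^*-r^2/2$, $z=S_{-r^2/2}z^*$. In the variables of \eqref{eq:rescale}, the point $(t^*,z^*)+(t',x',v')$ has coordinates
\[
s=\tfrac12+t'/r^2,\qquad y=\big(r^{-3}(x'-t'v^*),\,v'/r\big).
\]
Hence there is $\epsilon=\epsilon(\mathcal K)>0$ such that the cylinder in \eqref{eq:decay} contains the Euclidean ball $\mathfrak B$ with centre $(t^*,z^*)$ and radius $h_k=\epsilon r_k^3$. Writing $\xi$ for a space-time point, we deduce that
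\[
\E\int_{\mathfrak B}\int_{\mathfrak B}|u(\xi)-u(\xi')|^q\,\ud\xi\,\ud\xi'\le Ch_k^{\bar d+N/3}\mathcal N.
\]

The pairs $\xi,\xi'\in\mathcal K$ with $h_{k+1}/2<|\xi-\xi'|\le h_k/2$ are covered by at most $Ch_k^{-\bar d}$ sets $\mathfrak B\times\mathfrak B$ of this kind. The pairs with $|\xi-\xi'|>h_0/2$ are controlled directly by $\mathcal N$. Since $N/3=2\bar d+2$,
\[
\E\int_{\mathcal K}\int_{\mathcal K}\frac{|u(\xi)-u(\xi')|^q}{|\xi-\xi'|^{2\bar d+1}}\,\ud\xi\,\ud\xi'\le C\mathcal N\Big(1+\sum_{k\ge0}h_k^{N/3-2\bar d-1}\Big)\le C\mathcal N.
\]
Thus $\E\|u\|^q_{W^{\sigma,q}(\mathcal K)}\le C\mathcal N$ with $\sigma=(\bar d+1)/q<1$. On a ball in $\R^{\bar d}$, the space $W^{\sigma,q}$ embeds continuously into $C^{\sigma-\bar d/q}$ whenever $\sigma q>\bar d$ \cite[Theorem 8.2]{DPV12}. Here $\sigma-\bar d/q=1/q$.

Finally, $t\mapsto u_t$ is continuous in $L^2_{\rm loc}$. Hence, almost surely, the continuous representative agrees with $u_t$ almost everywhere in $z$ for every $t$.
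\end{proof}

\begin{remark}
(1) The deterministic proof normalizes $u$ by its oscillation over a whole cylinder. That quantity depends on the noise and on the lateral boundary values during the step. In Proposition \ref{prop:step}, the amplitude, the sign and the new centre are all $\mathscr F_0$-measurable. Values entering from outside appear only in $G$, with the factor $R^{-6m}$.

(2) As in the error analysis of \cite{CSZZ25}, the supremum over points stays outside the expectation throughout the recursion. Moving it inside costs a fixed negative power of $r_k$. The gain $r_k^N$ pays for this, because $N$ is chosen before $q$.
\end{remark}

The next theorem removes all moment assumptions and starts from the energy class (A1).

\begin{theorem}\label{thm:as}
Assume Hypothesis \ref{hyp}. Suppose that $\ff\le\ff_0+\Lambda_0|u|$, where $\Lambda_0$ is a constant and $\ff_0\ge0$ is progressively measurable with $\ff_0\in L^{q_0}_{\rm loc}((0,T)\times\mathcal O)$ almost surely. Then
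\[
\PP\Big(u\in C^{1/q_0}_{\rm loc}\big((0,T)\times\mathcal O\big)\Big)=1.
\]
\end{theorem}
\begin{proof}
\textit{Local integrability.} Suppose that $u\in L^p_{\rm loc}((0,T)\times\mathcal O)$ almost surely for some $p\in[2,q_0]$. By (A1), this holds for $p=2$. By Fubini's theorem, for almost every $t$ we have $u_t\in L^p_{\rm loc}(\mathcal O)$ almost surely. Take such a $t$, a point $z$, and a radius $r\le1$ so small that \eqref{eq:rescale} maps $[0,1]\times\overline{\D_2}$ into $(0,T)\times\mathcal O$. Countably many of the images of $(0,1)\times\D_1$ cover $(0,T)\times\mathcal O$.

Let $U$ be the rescaled solution. Define $Y$ and $G$ with exponent $p$, radius $R=2$, and the rescaled $\ff_0$. Then $Y_0[U]+G_1[U]<\infty$ almost surely. For $j\ge1$, put
\[
V^j=j^{-1}\one_{\{Y_0[U]\le j^p\}}U,\qquad\tau_j=1\wedge\inf\{s:G_s[V^j]\ge1\}.
\]
We have $Y_0[V^j]\le1$ and $G_1[V^j]\le j^{-2}G_1[U]$. Thus the event $\Omega_j=\{Y_0[U]\le j^p,\ \tau_j=1\}$ has probability tending to one. By Lemma \ref{lem:moment}(3), $U\in L^{p(1+\kappa)}((0,1)\times\D_1)$ almost surely on $\Omega_j$. Hence $u\in L^{p(1+\kappa)}_{\rm loc}$ almost surely.

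Since $\kappa$ does not depend on $p$, finitely many repetitions give $u\in L^{q_0}_{\rm loc}$ almost surely. Then also $\ff\in L^{q_0}_{\rm loc}$ almost surely.

\textit{Localization in probability.} Repeat the construction with $p=q_0$, now defining $G$ with $\ff$ itself. By \eqref{eq:higher}, $\E\sup_{s\le\tau_j}Y_s[V^j]\le C$. Define
\[
\hat V_s=\begin{cases}V^j_s,&s\le\tau_j,\\ P_{s-\tau_j}\big(\one_{\D_1}V^j_{\tau_j}\big),&s>\tau_j.\end{cases}
\]
This is a solution on $[0,1]\times\D_1$, with $A=\nabla\hat V$ and with $h$, $B$ and $\ff$ equal to zero after $\tau_j$. The semigroup is contractive on $L^{q_0}$, and $G_{\tau_j}[V^j]\le1$. Therefore $\hat V$ and its forcing belong to $L^{q_0}(\Omega\times(0,1)\times\D_1)$.

Theorem \ref{thm:moment} shows that $\hat V\in C^{1/q_0}_{\rm loc}((0,1)\times\D_1)$ almost surely. On $\Omega_j$, we have $U=j\hat V$. Let $j\to\infty$ and use the countable covering.
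\end{proof}

\begin{remark}
The exponent $1/q_0$ is not explicit. The forcing is required to lie in $L^{q_0}_{\rm loc}$, whereas scaling suggests that $L^p_{\rm loc}$ with $p>Q+2$ should suffice. We do not prove this, nor do we treat regularity at the initial time or at the boundary.
\end{remark}

\section{Examples}\label{S5}
We verify Hypothesis \ref{hyp} for three equations. All coefficients are progressively measurable, and a weak solution is one with the regularity in (A1). Since the theorems are local, they also apply on the torus.

\begin{example}[Linear equations]
Let $n=0$ or $n=d$, and consider
\[
\ud u+\T u\,\ud t=\big[\dv(a\nabla u+e_1u+F)+e_2\cdot\nabla u+e_3u+f\big]\ud t+\sum_k(b_k\cdot\nabla u+\gamma_ku+g_k)\,\ud\beta_k.
\]
Assume that $a,e_1,e_2,e_3,|b|_{\ell^2},|\gamma|_{\ell^2}$ are bounded and that \eqref{eq:parab} holds. By Young's inequality, (A3) holds with $\ff=C(|u|+|F|+|f|+|g|_{\ell^2})$. If $|F|+|f|+|g|_{\ell^2}\in L^{q_0}_{\rm loc}$ almost surely, then every weak solution is almost surely locally H\"older continuous. For $n=0$, this removes the smoothness assumption on the noise in the interior H\"older estimate of \cite{ASV25}, for forcing of this integrability. It also strengthens the pointwise continuity of \cite{DG17} to H\"older continuity of the sample paths.
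\end{example}

\begin{example}[Nonlinear conservative noise]
Let $n=0$, and consider
\[
\ud u=\dv\big(a(v,u)\nabla u+F(v,u)\big)\ud t+\sum_k\dv\big(\sigma_k(v,u)\big)\circ\ud\beta_k,
\]
understood in its It\^o form. Equations of this type arise in fluctuating hydrodynamics \cite{FG24}. Let $a$ be bounded and uniformly elliptic, and let $\sigma$ be of class $C^1$. Write $g_k$ for the divergence of $\sigma_k$ in its first argument. Assume that $|\partial_u\sigma|_{\ell^2}\le C$ and $|F|+|g|_{\ell^2}\le C(1+|u|)$. Then
\[
B_k=\partial_u\sigma_k\cdot\nabla u+g_k,\qquad A=a\nabla u+F+\tfrac12\sum_kB_k\,\partial_u\sigma_k,
\]
and consequently $\mathcal Q=a\nabla u\cdot\nabla u+F\cdot\nabla u-\frac12\sum_kB_kg_k$. Thus (A3) holds with $\ff=C(1+|u|)$, whatever the strength of the noise, and Theorem \ref{thm:as} applies. Here the transport coefficient $\partial_u\sigma_k(v,u)$ is a priori only as regular as the solution, so a theory for smooth noise coefficients does not apply.
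\end{example}

\begin{example}[Stochastic Vlasov--Fokker--Planck equation]
Adding a collision term to the equation studied in \cite{CSZZ25} gives
\[
\ud u+(v\cdot\nabla_xu+E\cdot\nabla u)\,\ud t+\sum_k\sigma_k(x)\cdot\nabla u\circ\ud\beta_k=\dv(a\nabla u+vu)\,\ud t.
\]
Let $E$, $|\sigma|_{\ell^2}$ and $a$ be bounded and measurable, and let $a$ be uniformly elliptic. In the It\^o form,
\[
A=\Big(a+\tfrac12\sum_k\sigma_k\otimes\sigma_k\Big)\nabla u+vu,\qquad h=-E\cdot\nabla u,\qquad B_k=-\sigma_k\cdot\nabla u.
\]
Hence $\mathcal Q=a\nabla u\cdot\nabla u+u\,v\cdot\nabla u$, and (A3) holds on bounded velocity sets with $\ff=C|u|$. Every weak solution is therefore almost surely locally H\"older continuous in $(t,x,v)$. This extends the H\"older estimate of \cite{WZ09,GIMV19} to stochastic electric fields with no spatial regularity.
\end{example}

\end{document}
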